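\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{chunk}[theorem]{}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rationality of Poincar\'e Series over Licci Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avramov, Kustin, and Miller proved in 1988 that modules over a local ring one link away from a complete intersection have rational Poincar\'e series. Apart from small codepth and special families, the question for rings that are arbitrarily many links away has remained open. We settle it in characteristic zero: every ring in the linkage class of a complete intersection is generalized Golod, so its finitely generated modules have rational Poincar\'e series with a common denominator. The proof follows the Tor algebra through a chain of links and identifies a basis for it with the lattice points of a region bounded by two quadrics.
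\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,\Bbbk)$ be a regular local ring. Two proper ideals $I$ and $J$ are \emph{linked} if $J=(\mathbf{x}):I$ and $I=(\mathbf{x}):J$ for a regular sequence $\mathbf{x}$. The ideal $I$, and the ring $R/I$, are \emph{licci} if finitely many links lead from $I$ to a complete intersection. The \emph{Poincar\'e series} of a finitely generated $R/I$-module $M$ is
\[
P_M(t)=\sum_{i\geq0}\dim_\Bbbk\Tor_i^{R/I}(M,\Bbbk)\,t^i.
\]
Anick \cite{An} showed that $P_\Bbbk(t)$ need not be a rational function, and B\o gvad \cite{Bo} gave Gorenstein examples.

Linkage is one of the main sources of positive results. Avramov, Kustin, and Miller \cite{AKM} proved rationality when $I$ has grade at most $3$, when $I$ is one link from a complete intersection, and when $I$ is Gorenstein and two links from a complete intersection. Jacobsson, Kustin, and Miller \cite{JKM} treated Gorenstein ideals of grade $4$, and Kustin and Palmer Slattery \cite{KPS} treated almost complete intersections of grade $4$ when $2$ is a unit. In higher grade, Kustin \cite{Ku1,Ku2} treated two families of licci ideals found by Huneke and Ulrich. These works leave open whether every licci ring has rational Poincar\'e series. To our knowledge this was unknown even in grade $4$. We prove the following, with no bound on the grade, the type, or the number of links.

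\begin{theorem}\label{main}
Let $R$ be a regular local ring containing $\mathbb{Q}$ and let $I$ be a licci ideal. The homotopy Lie algebra of $R/I$ has a free subalgebra of finite codimension. In particular, there is a nonzero polynomial $d(t)\in\mathbb{Z}[t]$ such that $d(t)P_M(t)\in\mathbb{Z}[t]$ for every finitely generated $R/I$-module $M$.
\end{theorem}

We also show that the Koszul complex of $R/I$ is a formal DG algebra. Our arguments use characteristic zero, and we make no claim in positive or mixed characteristic.

The method comes from the work of Hardesty \cite{Ha} on the realizability question in grade $3$, which builds on \cite{AKM}. There one chooses which minimal generators of $I$ enter the linking sequence, reads products in the Tor algebra of the link from the mapping cone, and iterates. We do this in every grade. To keep track of the choices we use the multigraded ideals that Guerrieri, Ni, and Weyman \cite{GNW1,GNW2} obtain from Kac--Moody groups. They proved that these ideals account for all licci ideals of grade $3$ and conjectured the same in higher grade; we prove the specialization statement that we need. The last step of our argument is modeled on the treatment of compressed rings by Rossi and \c{S}ega \cite{RS}.

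The multigrading gives each basis element of the Tor algebra a \emph{weight} between $0$ and $2\kappa$, for an integer $\kappa$ attached to the ideal. Table \ref{tab} shows an example. Elements of weight at most $\kappa/2$ are generated by an exterior algebra and at most one even element. We show that products of the remaining elements vanish after these generators, and possibly one more, are killed.

\begin{table}[h]
\centering
\begin{tabular}{|c|cccccc|}
\hline
weight & $\Tor_0$ & $\Tor_1$ & $\Tor_2$ & $\Tor_3$ & $\Tor_4$ & $\Tor_5$\\
\hline
0 & 1 & -- & -- & -- & -- & --\\
1 & -- & 6 & 1 & -- & -- & --\\
2 & -- & 1 & 21 & 21 & 1 & --\\
3 & -- & -- & -- & 1 & 6 & --\\
4 & -- & -- & -- & -- & -- & 1\\
\hline
\end{tabular}
\caption{Weights for the Huneke--Ulrich Gorenstein ideal of grade $5$, where $\kappa=2$.}\label{tab}
\end{table}

Section 2 sets up the multigrading and states three theorems on the Tor algebra. Their proofs use linkage and are given in the Appendix. Sections 3 and 4 study elements of small and of large weight, respectively, and Section 5 proves Theorem \ref{main}.

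\section{Background and Main Results}

From now on $\Bbbk$ has characteristic zero, and DG algebras are graded-commutative. We write $(n)_+=\max\{n,0\}$ and $[c]=\{1,\dots,c\}$.

\begin{chunk}\label{lie}
We use the following facts about the homotopy Lie algebra $\pi^*$.
\begin{enumerate}
\item If $\pi^*(R/I)$ has a free subalgebra of finite codimension, that is, if $R/I$ is \emph{generalized Golod}, then the Poincar\'e series of all finitely generated $R/I$-modules are rational with a common denominator \cite{Av94}.
\item Let $K$ be the Koszul complex over $R/I$ on a regular system of parameters of $R$. Then $\pi^{\geq3}(R/I)\cong\pi^{\geq3}(K)$, and $\pi^*(K)$ depends only on the quasi-isomorphism type of $K$. A morphism $Q\to A$ of connected DG $\Bbbk$-algebras with homotopy fiber $B$ gives Lie algebra maps $\pi^*(B)\to\pi^*(A)\to\pi^*(Q)$ that fit into a long exact sequence \cite{Av84}.
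\item If $B$ admits a trivial Massey operation, then $\pi^*(B)$ is free \cite{Av86}. Graded subalgebras of free graded Lie algebras are free \cite{Le}.
\end{enumerate}
\end{chunk}

\begin{setup}\label{lattice}
Fix $c\geq3$. Let $L$ be the free abelian group on $E_1,\dots,E_c$, on $F_1,F_2,\dots$, and on $G_1,G_2,\dots$. We call its elements \emph{classes}. For a class
\[
D=-\sum_{i\leq c}m_iE_i+\sum_jb_jF_j+\sum_ra_rG_r
\]
set $a=\sum a_r$, $b=\sum b_j$, and $h=a+b-\sum_{i\leq c}m_i$. Give $L$ the bilinear form
\[
D\cdot D'=ab'+a'b-\sum_{i\leq c}m_im_i'-\sum_jb_jb_j'-\sum_ra_ra_r'.
\]
Put $E_{c+j}=F_j$ and $m_l(D)=D\cdot E_l$ for all $l\geq1$. Thus $m_{c+j}=a-b_j$, while $D\cdot G_r=b-a_r$.

Let $W$ be generated by the reflections $X\mapsto X+(X\cdot\alpha)\alpha$, where $\alpha$ is the difference of two distinct elements of $\{E_i,F_j\}$ or of $\{E_i,G_r\}$. It preserves $h$ and the form. This is the Cremona action studied by Mukai \cite{Mu}. For $i\leq c$, the reflections in $E_i-F_j$ and $E_i-G_r$ are called an \emph{$F$-swap} and a \emph{$G$-swap at $i$}.

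Let
\[
\Gamma=-\sum_{i\leq c}\delta_iE_i+\sum_j\lambda_jF_j+\sum_r\mu_rG_r
\]
lie in the orbit $WE_1$. Set $k=a(\Gamma)$, $k'=b(\Gamma)$, $\kappa=k-1$, and $\kappa'=k'-1$. The \emph{weight} of $D$ is $w(D)=D\cdot\Gamma$. Write $\delta_l=w(E_l)$ for all $l$ and $\gamma_r=w(G_r)$, so that $\delta_{c+j}=k-\lambda_j$ and $\gamma_r=k'-\mu_r$. For a finite set $S$ put $E_S=\sum_{l\in S}E_l$ and $\delta_S=w(E_S)$. The equations $h(\Gamma)=1$ and $\Gamma^2=-1$ read
\begin{equation}\label{gamma}
\delta_{[c]}=k+k'-1,\qquad \sum_{i\leq c}\delta_i^2+\sum\lambda_j^2+\sum\mu_r^2=2kk'+1.
\end{equation}
Up to notation, these are the equations for the pairs of partitions in \cite{GNW2}.

Setup \ref{rep} shows that $\lambda_j,\mu_r\geq0$ and that distinct elements of $WE_1$ have nonnegative product. It follows that $k=0$ only when $\Gamma$ is some $E_l$, and $k'=0$ only when $\Gamma$ is some $E_i$ or $G_r$. If $k,k'\geq1$, then $0\leq\delta_i\leq\min\{k,k'\}$ for $i\leq c$, and all $\delta_l$ and $\gamma_r$ are nonnegative.
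\end{setup}

A swap at $i$ replaces $\delta_i$ by $\delta_{c+j}$ or by $\gamma_r$. We call it \emph{descending} if this lowers $k+k'$. The next lemma is a form of Noether's inequality for Cremona transformations.

\begin{lemma}\label{descent}
Let $k,k'\geq1$ and let $S\subseteq[c]$ satisfy $\delta_S\geq k$. There is a descending $F$-swap, or a descending $G$-swap at an index in $S$. In particular, there is a descending swap.
\end{lemma}

\begin{proof}
Put $f=\min\delta_{c+j}$ and $g=\min\gamma_r$. If the claim fails, then
\[
\sum_{i\leq c}\delta_i^2\leq\delta_S\min\{f,g\}+(\delta_{[c]}-\delta_S)f\leq kg+(k'-1)f.
\]
Also $\sum\lambda_j^2\leq(k-f)k'$ and $\sum\mu_r^2\leq(k'-g)k$. The total is at most $2kk'-f$, contrary to \eqref{gamma}. For the last assertion take $S=[c]$.
\end{proof}

Call $\Gamma$ \emph{sorted} if $\delta_1\leq\delta_2\leq\cdots$ and $\mu_1\geq\mu_2\geq\cdots$. If $\Gamma$ is sorted and $k\geq2$, the lemma gives $\gamma_1<\delta_c$. Equivalently,
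\begin{equation}\label{HU}
\delta_1+\dots+\delta_{c-1}\leq k+\mu_1-2\leq2\kappa.
\end{equation}
This is an analogue of the degree bound of Huneke and Ulrich \cite{HU}.

\begin{notation}
Put $\eps(D)=(w(D)-\kappa)_+$ and $q(D)=\frac12(D^2-2a+h)$. Then $q(D+D')=q(D)+q(D')+D\cdot D'$, and
\begin{equation}\label{q}
2q(D)=2ab-\sum a_r(a_r+1)-\sum b_j(b_j-1)-\sum_{i\leq c}m_i(m_i+1).
\end{equation}
Set
\[
\Omega=\{D\in L: 0\leq a(D)\leq\kappa\text{ and }q(D)\geq\eps(D)\}.
\]
The classes $E_S$ with $S\subseteq[c]$ are called \emph{Koszul}.
\end{notation}

For $k\geq1$, Setup \ref{rep} attaches to $\Gamma$ a multigraded ideal $I_\Gamma$. Its Tor algebra $A=A(\Gamma)$ is graded by $L$, and $A_D$ lies in homological degree $h(D)$. Reflections that permute the $E_l$, or the $G_r$, do not change $A$ up to isomorphism, so we may always sort $\Gamma$. The next three theorems are proved in the Appendix.

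\begin{theorem}\label{model}
Let $R$ be a complete regular local ring with coefficient field $\Bbbk$, and let $I$ be a licci ideal of grade $c\geq3$. For some $\Gamma$, the Koszul complex $K$ is quasi-isomorphic as a DG $\Bbbk$-algebra to $A(\Gamma)$ with zero differential.
\end{theorem}

\begin{theorem}\label{basis}
Let $k\geq1$.
\begin{enumerate}
\item The algebra $A$ has a basis $\{v_D\}_{D\in\Omega}$ with $v_D\in A_D$.
\item One has $q(D)\leq\eps(D)$ for every class with $0\leq a(D)\leq k$.
\item If $D\in\Omega$, then $0\leq a_r\leq b$, $b_j\geq0$, $h(D)\leq c$, and $0\leq w(D)\leq2\kappa$. Moreover, $a_r=0$ if $\mu_r=0$, and $b_j=0$ if $\lambda_j=0$.
\item If $D\in\Omega$ is not Koszul, then $w(D)\geq\min_j\delta_{c+j}$. If in addition $h(D)=c$, then $D=E_{[c]}+\Gamma-G_r$ for some $r$.
\item The classes in $\Omega$ with $h=1$ are the $E_l$ with $\delta_l\leq\kappa$. We write $e_l=v_{E_l}$.
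\end{enumerate}
\end{theorem}

\begin{theorem}\label{products}
If $E_l$, $D$, and $D+E_l$ lie in $\Omega$, then $e_lv_D\neq0$ in each of the following cases:
\[
\text{(i) } w(D+E_l)\leq\kappa,\qquad\text{(ii) } w(D)\geq\kappa,\qquad\text{(iii) } w(D+E_l)=k.
\]
Moreover: (iv) if $\Gamma$ is sorted, $k\geq2$, $z=F_1+G_1$, and $j\geq1$ satisfies $jw(z)\leq\kappa/2$, then $v_z^j\neq0$.
\end{theorem}

We record two numerical consequences of Theorem \ref{basis}.

\begin{lemma}\label{bounds}
Let $D\in\Omega$ and $u\geq0$.
\begin{enumerate}
\item If $w(D)=\kappa-u$, then $-1\leq m_l(D)\leq(\delta_l-u)_+$.
\item If $w(D)=\kappa+u$, then $\min\{\delta_l,u\}-1\leq m_l(D)\leq\delta_l$.
\item If $X\in\Omega$ has $w(X)\leq\kappa$ and $a(X)\leq1$, then $D\cdot X\leq\eps(D+X)-\eps(D)$, and equality is necessary for $D+X\in\Omega$.
\end{enumerate}
In (i) and (ii), the lower bound is attained if and only if $D-E_l\in\Omega$, and the upper bound is attained if and only if $D+E_l\in\Omega$.
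\end{lemma}

\begin{proof}
By Theorem \ref{basis}(ii) we have $q=\eps$ on $\Omega$. Apply the same statement to $D\pm E_l$ and to $D+X$, using $q(E_l)=q(X)=0$ and $q(-E_l)=-1$.
\end{proof}

\begin{lemma}\label{small}
Let $D\in\Omega$ have $m_i\in\{0,-1\}$ for $i\leq c$, and suppose that $a_r<b$ and $b_j\leq a$ for all $r$ and $j$. Then $2q(D)\geq b$. Equality forces $a_r\in\{0,b-1\}$ and $b_j\in\{0,a\}$ for all $r$ and $j$.
\end{lemma}

\begin{proof}
In \eqref{q}, the first sum is at most $ab$, the second is at most $b(a-1)$, and the third is zero.
\end{proof}

\section{Light Classes}

In this section we remove generators of weight zero and describe the classes of small weight.

\begin{setup}\label{reduced}
Let $\Gamma$ be sorted. If $k=1$, then $\kappa=0$ and $A$ is the exterior algebra on the $e_l$ with $\delta_l=0$, by Theorems \ref{basis} and \ref{products}. Assume from now on that $k\geq2$.

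Put $S_0=\{l:\delta_l=0\}$, which is contained in $[c-1]$ by \eqref{gamma}. By Lemma \ref{bounds} and Theorem \ref{products}(i),(ii), the algebra $A$ is the tensor product of the exterior algebra on $\{e_l\}_{l\in S_0}$ and the subalgebra spanned by the $v_D$ with $m_l(D)=0$ for $l\in S_0$. Replace $A$ by this subalgebra, delete these $E_l$ from $L$, renumber, and decrease $c$ accordingly. Formulas \eqref{gamma}--\eqref{q} and the statements \ref{basis}--\ref{small} remain valid. For the assertions involving $h(D)\leq c$ or $h(D)=c$, apply the original ones to $D+E_{S_0}$. We now have $\delta_1\geq1$, and every nonzero class in $\Omega$ has weight at least $\delta_1$.

A class in $\Omega$ is \emph{light} if its weight is at most $\kappa/2$. Otherwise its weight is at least $k/2$, and it is \emph{heavy}. Put $\X=\{l:\delta_l\leq\kappa/2\}$. By Lemma \ref{bounds}(i), a light class $D$ has $m_l(D)\in\{0,-1\}$ for all $l\in\X$.

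The class $z=F_1+G_1$ has $h(z)=2$, $z^2=q(z)=0$, and $w(z)=\delta_{c+1}+\gamma_1$. If $z$ is light, then $[c+1]\subseteq\X$ and $m_l(z)=0$ for all $l\in\X$.
\end{setup}

\begin{proposition}\label{light}
If $D\neq0$ is light and $m_l(D)=0$ for all $l\in\X$, then $z$ is light and $D$ is a positive multiple of $z$.
\end{proposition}

\begin{proof}
The hypothesis excludes Koszul classes, so $b\geq1$ by \eqref{q}, and $\delta_{c+1}\leq w(D)$. Hence $[c]\subseteq\X$ and $m_i=0$ for $i\leq c$. If $m_{c+j}=-1$, then $D-F_j\in\Omega$, so $\delta_{c+j}\leq w(D)$ and $c+j\in\X$, a contradiction. Thus $b_j\leq a$ for all $j$. Since $q(D)=0$, Lemma \ref{small} gives $a_r=b$ for some $r$. Now \eqref{q} yields
\[
a(b-1)\leq b\,(\max_jb_j-1).
\]
If $b\geq2$, then this and $a\geq b$ force $D=a(F_j+G_r)$ for some $j$.

If $b=1$, then $D$ is the sum of one $F_j$ and $a$ distinct classes $G_r$. Were $a\geq2$, we would have
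\[
w(D)\geq\delta_{c+j}+2k'-k\geq\delta_{c+j}+2\lambda_j-k=\lambda_j.
\]
Together with $w(D)\geq\delta_{c+j}$ this gives $2w(D)\geq k$, which is false.

In both cases $D$ is a multiple of a light class $F_j+G_r$. Then $z$ is light, because $\Gamma$ is sorted. Lemma \ref{bounds}(iii) gives $z\cdot(F_j+G_r)\leq0$, which holds only for $j=r=1$.
\end{proof}

\section{Heavy Classes}

In this section we bound the weight of a product of two heavy classes from below. We keep Setup \ref{reduced}. A \emph{crossing} at $l$ is a pair $D,D+E_l\in\Omega$ with $w(D)<\kappa<w(D+E_l)$.

\begin{lemma}\label{crossing}
\begin{enumerate}
\item If there is a crossing at $l$, then $c\geq5$. If $c=5$, then $\delta_l=2$.
\item Let $c=4$. If $D_1,D_2,D_1+D_2\in\Omega$, with $h(D_i)=2$ and $w(D_i)<\kappa$, then $w(D_1)=w(D_2)=\kappa-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $c\leq5$. Embed $L$ in the real space in which $a$ and $b$ are coordinates independent of the $m_i$, $b_j$, and $a_r$. The form on this space has exactly one positive direction. Let $P$ and $P'$ be the null vectors with $P\cdot D=a$ and $P'\cdot D=b$, so that $P\cdot P'=1$. The vector $\rho=P+P'-E_{[c]}$ satisfies $\rho\cdot D=h(D)$ and $\rho^2=2-c$.

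In (i), put $Z=E_l$, $N=P-D$, $h=h(D)$, $u=\kappa-w(D)$, and $u'=\delta_l-u$. In (ii), Theorem \ref{basis}(iv) gives $D_1+D_2=E_{[c]}+\Gamma-G_r$. Here put $Z=P-P'+G_r$, $N=P-D_1$, $h=2$, $u=\kappa-w(D_1)$, and $u'=\kappa-w(D_2)$.

In both cases $u,u'\geq1$. With $\delta=u+u'$ we have
\[
Z^2=-1,\quad Z\cdot\rho=1,\quad Z\cdot\Gamma=\delta,\quad N^2=-h,\quad N\cdot\rho=1-h,\quad N\cdot\Gamma=u+1,\quad N\cdot Z=-u'.
\]
In (i), the last equation is Lemma \ref{bounds}(i). In (ii), it follows by squaring the identity $P-D_2=\rho+Z-\Gamma-N$. Replacing $N$ by $\rho+Z-\Gamma-N$ preserves these equations, with $h$ replaced by $c-h$ and with $u$ and $u'$ exchanged. So we may assume $h\leq2$.

The plane spanned by $Z$ and $\Gamma$ contains a positive vector, so its orthogonal complement is negative definite. Put $\theta=(u'-1)/(\delta-1)$, so that $0\leq\theta<1$. The projections of $N$ and $\rho$ to the complement satisfy
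\[
-N_\perp^2=h-1-2u\theta,\qquad -N_\perp\cdot\rho_\perp=h-2\theta,\qquad -\rho_\perp^2=c-2+\frac{2}{\delta-1}.
\]
If $u'\geq2$, then $2u\theta\geq1$. Hence, unless $h=2$ and $u'=1$, either the first number is negative, or it is zero and the second is not. Both are impossible. For $h=2$ and $u'=1$, the Cauchy--Schwarz inequality gives
\[
c-2+\frac{2}{\delta-1}\geq4.
\]
Thus $(c,\delta)$ is $(4,2)$, $(5,2)$, or $(5,3)$, which proves (ii).

For $(4,2)$ and $(5,3)$ equality holds, so $N_\perp=\frac12\rho_\perp$. In case (i), consider the functional $a-\sum a_r$. It vanishes on $Z$ and $\Gamma$, is an integer on $N$, and equals $1$ on $\rho$. This contradicts $N_\perp=\frac12\rho_\perp$ and leaves only $(5,2)$.
\end{proof}

\begin{proposition}\label{heavy}
Let $D_1$ and $D_2$ be heavy, suppose $D=D_1+D_2\in\Omega$, and put $u=w(D)-\kappa\geq1$. Then one of the following holds:
\begin{enumerate}
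\item $u\geq\delta_1$;
\item $w(D_1)=w(D_2)=k/2$ and $2\leq\delta_1\leq\kappa/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\delta=\delta_1$ and $u_i=\kappa-w(D_i)$, so that $u_i\leq k/2-1$ and $u+u_1+u_2=\kappa$. Suppose $u<\delta$. If $u_1\leq0$, then $u\geq w(D_2)\geq\delta$. Hence $u_1\geq1$, and likewise $u_2\geq1$.

First let $\delta\leq\kappa/2$. If $u=1$, then (ii) holds, so assume $u\geq2$ and hence $\delta\geq3$. Lemma \ref{bounds} gives
\[
u-1\leq m_1(D)\leq(\delta-u_1)_++(\delta-u_2)_+.
\]
Whether one or both of the summands on the right are positive, this implies $\delta\geq k/2-1$. Then \eqref{HU} gives $(c-1)\delta\leq4\delta+2$, so $c\leq5$. As $u_i\leq\delta$, the right side equals $2\delta-\kappa+u$, which is at most $u$.

If $m_1(D)=u-1$, then $D-E_1,D$ is a crossing. Otherwise $\delta=\kappa/2>u_1$ and $m_1(D_1)=\delta-u_1$, so $D_1,D_1+E_1$ is a crossing. Both contradict Lemma \ref{crossing}(i).

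Now let $\delta>\kappa/2$. Then $c\leq4$ by \eqref{HU}. If $h(D_1)=1$, then $D_2,D$ is a crossing, which is impossible. The same applies to $D_2$. So $c=4$ and $h(D_1)=h(D_2)=2$, and Lemma \ref{crossing}(ii) gives $u=k-3$; in particular $k\geq4$. Writing $D=E_{[c]}+\Gamma-G_r$, we find $\mu_r=u+1=k-2\geq k/2$, and so $\mu_1=k-2$. Since $\delta>u$, inequality \eqref{HU} gives $3(k-2)\leq2k-4$, a contradiction.
\end{proof}

\section{Poincar\'e Series}

In this section we construct a map to $A$ from a complete intersection and show that its homotopy fiber admits a trivial Massey operation.

\begin{setup}\label{fiber}
Keep Setup \ref{reduced}. If $\delta_\X>\kappa/2$, put $\X'=\X$. If $\delta_\X\leq\kappa/2$, let $*$ be the least index outside $\X$ and put $\X'=\X\cup\{*\}$. In the second case $*\leq c$ by \eqref{gamma}, and $\delta_*\leq\kappa$ because $I_\Gamma$ needs at least as many generators as its grade. Also in that case $z$ is not light, and
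\begin{equation}\label{star}
w(D)\geq\delta_*\quad\text{for every heavy }D,
\end{equation}
by Theorem \ref{basis}(iv). In both cases $1\in\X'$.

If $z$ is light, let $Z=\Bbbk[v_z]\subseteq A$, and let $n$ be least with $v_z^n=0$. Otherwise let $Z=\Bbbk$. Put $Q=\bigwedge(e_l:l\in\X')\otimes Z$. The homotopy fiber of $Q\to A$ is
\[
B=A\otimes M,\qquad M=\Bbbk[\,y_l\ (l\in\X'),\ \xi,\ \eta\,],\qquad \partial y_l=e_l,\quad\partial\xi=v_z,\quad\partial\eta=v_z^{n-1}\xi.
\]
Here $\xi$ is odd, the other variables are even, and $\xi$ and $\eta$ are omitted when $Z=\Bbbk$. Give $y_l$, $\xi$, and $\eta$ the classes $E_l$, $z$, and $nz$, so that $\partial$ preserves classes. Consider a term of class $\Delta$ with coefficient $v_D$, in which $y_l$ has exponent $n_l$. Then
\begin{equation}\label{count}
m_l(\Delta)=m_l(D)-n_l\quad\text{for }l\in\X'.
\end{equation}

Let $\mathfrak{b}\subseteq A$ be spanned by the $v_D$ with $D$ heavy. Let $\mathfrak{c}\supseteq\mathfrak{b}^2$ be spanned by the $v_D$ with $D$ a sum of two heavy classes.
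\end{setup}

\begin{lemma}\label{R1}
Every cycle of positive degree in $B$ is homologous to a cycle in $\mathfrak{b}\otimes M$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a homogeneous cycle of class $\Delta$.

Suppose $m_l(\Delta)<0$ for some $l\in\X$. Let $\mathcal{O}$ be the set of light classes with $m_l=0$. Every light class lies in $\mathcal{O}$ or in $\mathcal{O}+E_l$, and $e_lv_D\neq0$ for $D\in\mathcal{O}$ by Theorem \ref{products}(i). By subtracting boundaries of terms with coefficients in $\mathcal{O}$, we remove from $\zeta$ all terms with coefficients in $\mathcal{O}+E_l$. The terms introduced in doing so have coefficients with $m_l=0$.

A term of $\zeta$ with coefficient in $\mathcal{O}$ is divisible by $y_l$, by \eqref{count}. So it contributes to $\partial\zeta$ a nonzero term with coefficient in $\mathcal{O}+E_l$. Only a term of $\zeta$ whose coefficient has $m_l=-1$ and smaller weight could cancel this contribution. Such a coefficient lies in $\mathcal{O}+E_l$, and these terms have been removed. Hence $\zeta\in\mathfrak{b}\otimes M$.

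Suppose instead that $m_l(\Delta)\geq0$ for all $l\in\X$, and that $\zeta$ has a term with light coefficient $v_D$. By \eqref{count} and Proposition \ref{light}, this term involves no $y_l$ with $l\in\X$, and $D=jz$ with $j\geq0$.

If $z$ is not light, the term is a positive power of $y_*$. No other term can cancel its boundary, so this case does not occur. If $z$ is light, then $\Delta$ is a multiple of $z$. Since $q(jz-\sum n_lE_l)=-\frac12\sum n_l(n_l+1)$, no term of class $\Delta$ involves any $y_l$. Thus $B_\Delta$ is the direct sum of two complexes. The first has coefficients in $Z$ and is exact in positive degrees, as $Z[\xi,\eta]$ resolves $\Bbbk$. The second has coefficients $v_{jz}$ with $j\geq n$, and these are heavy by Theorem \ref{products}(iv).
\end{proof}

\begin{lemma}\label{R2}
Every cycle in $\mathfrak{c}\otimes M$ is the boundary of an element of $\mathfrak{b}\otimes M$.
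\end{lemma}

\begin{proof}
We use the following observation. Let $N\subseteq A$ be a $Q$-submodule with a basis consisting of elements $v_D$ and $e_lv_D$, where all these classes $D$ have the same value $m_l(D)=m$. Then
\begin{equation}\label{free}
(N\otimes M)_\Delta\text{ is exact whenever }m_l(\Delta)\neq m.
\end{equation}
To see this, filter by the degree in the variables other than $y_l$. The homology of the associated graded complex is spanned by the terms with coefficients $v_D$ and no factor $y_l$.

\emph{Step 1: the submodules.} For $l\in\X'$, let $N_l$ be spanned by the $v_D$ and $e_lv_D$ with $w(D)\geq\kappa$ and $m_l(D)=\delta_l$. By Lemma \ref{bounds}(ii) and Theorem \ref{products}(ii), this is a $Q$-submodule of $\mathfrak{b}$ to which \eqref{free} applies with $m=\delta_l$. It contains every $v_D$ of weight at least $\kappa+\delta_l$.

Now let $D=D_1+D_2$ be as in Proposition \ref{heavy}(ii), and let $N_D$ be spanned by $v_{D-E_1}$ and $v_D$. Lemma \ref{bounds} gives $m_1(D)=0$ and $D-E_1\in\Omega$. By Theorem \ref{products}(iii), $e_1v_{D-E_1}\neq0$. Also $N_D\subseteq\mathfrak{b}$, since $k-\delta_1>\kappa/2$. We claim that the other generators of $Q$ annihilate $N_D$, so that \eqref{free} applies with $l=1$ and $m=1$.

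Let $X\neq E_1$ be the class of a light generator of $Q$. Lemma \ref{bounds}(iii) gives $D_i\cdot X\leq0$, so $(D-E_1)\cdot X=D\cdot X\leq0$. Since $w(X)\geq\delta_1$, the same lemma shows that neither $D-E_1+X$ nor $D+X$ lies in $\Omega$.

It remains to treat $e_*$, when it is present. Here $\delta_*=k/2$ by \eqref{star}, so $m_*(D)\leq2$ by Lemma \ref{bounds}(i). If $\delta_1=k/2-1$, then $\X=\{1\}$ and \eqref{HU} gives $c\leq4$. This is impossible, because $D-E_1,D$ is a crossing. So $\delta_1\leq k/2-2$. For $D-E_1+E_*$ or $D+E_*$ to lie in $\Omega$, we would need $m_*(D)=\delta_*-\delta_1+1\geq3$ or $m_*(D)=\delta_*\geq4$. This proves the claim.

\emph{Step 2: reduction to $N_1$.} By Proposition \ref{heavy}, $\mathfrak{c}$ lies in the direct sum of $N_1$ and the modules $N_D$. Let $\zeta\in\mathfrak{c}\otimes M$ be a homogeneous cycle of class $\Delta$. A component of $\zeta$ in $N_D\otimes M$ has $m_1(\Delta)\leq0$, so it is a boundary by \eqref{free}. We may therefore assume $\zeta\in N_1\otimes M$ and, again by \eqref{free}, that $m_1(\Delta)=\delta_1$.

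Let $v_D$ be any coefficient of $\zeta$. Write $D=D_1+D_2$ with $D_i$ heavy, and put $u=w(D)-\kappa\geq\delta_1$ and $u_i=\kappa-w(D_i)$. By \eqref{count} we have $m_1(D)=\delta_1$, so $D+E_1\in\Omega$ and $2\delta_1\leq u+\delta_1\leq\kappa$. Hence $1\in\X$. Lemma \ref{bounds}(i) now shows that, up to exchanging $D_1$ and $D_2$,
\begin{equation}\label{alt}
u_1\leq0,\qquad\text{or}\qquad u_1,u_2\geq1\text{ and }u_1+u_2\leq\delta_1.
\end{equation}
In both cases $u\geq\kappa/2$. Thus $\zeta\in N_l\otimes M$ for every $l\in\X$, and \eqref{free} finishes the proof unless $m_l(\Delta)=\delta_l$ for all $l\in\X$.

\emph{Step 3: the remaining case.} Now $m_l(D)=\delta_l$ for all $l\in\X$, so $D+E_\X\in\Omega$ and $u+\delta_\X\leq\kappa$. In particular $\delta_\X\leq\kappa/2$, and $e_*$ is present.

We claim that $u\geq\delta_*$. If $u_1\leq0$, this follows from $u\geq w(D_2)$ and \eqref{star}. In the other case of \eqref{alt}, we have $\delta_\X\leq u_1+u_2\leq\delta_1$. So $\X=\{1\}$, $u_1+u_2=\delta_1$, and $m_1(D_1)=\delta_1-u_1$. Then $D_1,D_1+E_1$ is a crossing, so $c\geq5$, and \eqref{HU} gives
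\[
3\delta_*\leq2\kappa-\delta_1\leq3(\kappa-\delta_1)=3u.
\]

Thus $\zeta\in N_*\otimes M$. Since $u+\delta_*>\kappa$, the class $D+E_*$ is not in $\Omega$. Hence $m_*(\Delta)\leq m_*(D)<\delta_*$, and \eqref{free} applies.
\end{proof}

\begin{chunk}\textbf{Proof of Theorem \ref{main}.}
Completion preserves the hypothesis and the homotopy Lie algebra. Replacing $I\subseteq R$ by $(I,T)\subseteq R[[T]]$ raises the grade and keeps the ideal licci, so we may assume $c\geq3$. By Theorem \ref{model} and \ref{lie}(ii), it suffices to show that $\pi^{>s}(A)$ is free for large $s$. An exterior factor on elements of degree $1$ affects only $\pi^2$, so we may work in Setups \ref{reduced} and \ref{fiber}.

By Lemma \ref{R1}, a basis $\{\beta_\lambda\}$ of $\mathrm{H}_{\geq1}(B)$ is represented by cycles $\nu(\beta_\lambda)\in\mathfrak{b}\otimes M$. Suppose $\nu$ has been defined, with values in $\mathfrak{b}\otimes M$, on tuples of length less than $p$, and satisfies the Massey relations there. Then
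\[
\sum_{i=1}^{p-1}\pm\,\nu(\beta_{\lambda_1},\dots,\beta_{\lambda_i})\,\nu(\beta_{\lambda_{i+1}},\dots,\beta_{\lambda_p}),
\]
with the usual signs, is a cycle in $\mathfrak{c}\otimes M$. By Lemma \ref{R2} it is the boundary of an element $\nu(\beta_{\lambda_1},\dots,\beta_{\lambda_p})$ of $\mathfrak{b}\otimes M$. Thus $B$ admits a trivial Massey operation, and $\pi^*(B)$ is free.

The Lie algebra $\pi^*(Q)$ is finite dimensional, so $\pi^{>s}(A)\cong\pi^{>s}(B)$ for large $s$. This Lie algebra is free by \ref{lie}(iii). The statement about Poincar\'e series follows from \ref{lie}(i). \qed
\end{chunk}

\appendix
\section{Tor Algebras along a Chain of Links---Proofs}

\begin{setup}\label{rep}
The construction follows \cite{GNW1,GNW2}. Fix $d,t\geq2$, large enough that $\Gamma$ lies in the orbit of $E_1$ under the reflections that involve only $F_j$ with $j\leq d$ and $G_r$ with $r\leq t$. With respect to the negative of the form, the classes
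\[
E_l-E_{l+1}\ \ (l<c+d),\qquad E_c-G_1,\qquad G_r-G_{r+1}\ \ (r<t)
\]
are the simple roots of a T-shaped diagram. Let $\mathfrak{g}$ be the corresponding Kac--Moody algebra over $\Bbbk$, and let $V=V(E_1)$ be the irreducible module of highest weight $E_1$. For $\Theta$ in the orbit of $E_1$, let $p_\Theta\in V$ be an extremal vector. The $p_{E_l}$ span the standard representation of a subalgebra $\mathfrak{sl}_{c+d}$. The $p_{E_i}$ with $i\leq c$ and the $p_{G_r}$ span that of a subalgebra $\mathfrak{sl}_{c+t}$.

Every $\mathfrak{g}$-weight $\Theta\neq E_1$ of $V$ is obtained from $E_1$ by subtracting simple roots, among them $E_1-E_2$. Hence $\Theta\cdot E_1\geq0$, and $\Theta$ has nonnegative coefficients on $F_d$ and $G_t$. By symmetry, $\Theta\cdot\Gamma\geq0$ whenever $\Theta\neq\Gamma$, and all coefficients on the $F_j$ and $G_r$ are nonnegative. This proves the assertions in Setup \ref{lattice}.

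Let $\C=\bigoplus_{n\geq0}V(nE_1)$, with the Cartan product, and let $U=U_\Gamma$ be the degree zero part of $\C[p_\Gamma^{-1}]$. This is the coordinate ring of a translate of the big cell in the flag scheme of \cite{Ka}. It is a polynomial ring in at most countably many variables. The ideals and modules below are extended from a subring in finitely many of them.

The ring $U$ is multigraded: if $v\in V$ has $\mathfrak{g}$-weight $\Theta$, then $v/p_\Gamma$ has multidegree $\Theta-\Gamma$. Taking the product with $\Gamma$ gives a positive $\mathbb{Z}$-grading, whose irrelevant ideal we denote by $\mathfrak{n}$. An element of homological degree $i$ and multidegree $X$ is assigned the \emph{class} $X+i\Gamma$. Its weight is then its $\mathbb{Z}$-degree minus $i$. Put
\[
f_l=p_{E_l}/p_\Gamma,\qquad g_r=p_{G_r}/p_\Gamma,\qquad\mathbf{x}=f_1,\dots,f_c,
\]
\[
I_\Gamma=(f_1,\dots,f_{c+d}),\qquad J_\Gamma=(\mathbf{x},g_1,\dots,g_t),
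\]
and let $A=\Tor^U_\bullet(U/I_\Gamma,\Bbbk)$ and $A'=\Tor^U_\bullet(U/J_\Gamma,\Bbbk)$.

The construction is symmetric in $F$ and $G$, and a prime denotes the mirror notion, as in $\Omega'$ and $q'$. A reflection $s$ lifts to an isomorphism $U_\Gamma\cong U_{s\Gamma}$. An $F$-swap identifies $I_\Gamma$ with $I_{s\Gamma}$, and a $G$-swap identifies $J_\Gamma$ with $J_{s\Gamma}$.

The first $c$ simple roots and $E_c-G_1$ form a diagram of type $D_{c+1}$, and $p_{E_1}$ generates its vector representation. The invariant quadric of this representation is a highest weight vector in $\operatorname{Sym}^2V$ of $\mathfrak{g}$-weight $F_1+G_1$, so it vanishes in $\C$. By symmetry we obtain, for $i\leq c$ and up to a nonzero scalar,
\begin{equation}\label{quadric}
f_{c+j}\,g_r\equiv f_i\cdot p_{F_j+G_r-E_i}/p_\Gamma\pmod{(\mathbf{x}\setminus f_i)}.
\end{equation}
\end{setup}

\begin{lemma}\label{link}
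If $\Gamma\notin\{E_1,\dots,E_c\}$, then $\mathbf{x}$ is a regular sequence in $\mathfrak{n}$, each of $I_\Gamma$ and $J_\Gamma$ is perfect of grade $c$ or the unit ideal, and
\[
J_\Gamma=(\mathbf{x}):I_\Gamma,\qquad I_\Gamma=(\mathbf{x}):J_\Gamma.
\]
\end{lemma}

\begin{proof}
If $\Gamma=G_r$, then $\mathbf{x}$ consists of independent elements of degree $1$, $J_\Gamma=U$, and $I_\Gamma=(\mathbf{x})$ by \eqref{quadric}. The case $\Gamma=F_j$ is symmetric. Otherwise we induct on $k+k'$. By Lemma \ref{descent} and symmetry, we may assume that the reflection in $E_i-F_j$ is descending. By induction, $I_\Gamma$ is perfect of grade $c$.

Suppose $f_1,\dots,f_n$ is regular, with $n<c$. Its associated primes have height $n$, and in characteristic zero they are stable under derivations that preserve the ideal \cite{Se}. The algebra $\mathfrak{g}$ acts on $U$ by derivations. For $l>n+1$, the root vector for $E_l-E_{n+1}$ preserves $(f_1,\dots,f_n)$ and sends $f_{n+1}$ to a nonzero multiple of $f_l$ modulo $(f_{n+1})$. So an associated prime containing $f_{n+1}$ would contain $I_\Gamma$, which is impossible. Hence $\mathbf{x}$ is regular.

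Modulo $\mathbf{x}\setminus f_i$, both $f_i$ and $f_{c+j}$ are nonzerodivisors. By induction, $(f_{c+j}):I_\Gamma$ is generated there by $f_{c+j}$ and the elements $p_{F_j+G_r-E_i}/p_\Gamma$. Multiplying by $f_i/f_{c+j}$ and using \eqref{quadric} gives $(\mathbf{x}):I_\Gamma=J_\Gamma$. The remaining assertions hold for any link of a perfect ideal \cite{PS}.
\end{proof}

\begin{chunk}\label{cone}
Let $\Lambda=\Tor^U_\bullet(U/(\mathbf{x}),\Bbbk)$. This is the exterior algebra with basis $e_S=\prod_{i\in S}e_i$, for $S\subseteq[c]$. The inclusion $I_\Gamma/(\mathbf{x})\to U/(\mathbf{x})$ is obtained from $U/(\mathbf{x})\to U/J_\Gamma$ by applying $\Ext_U^c(-,U)$. As in \cite{AKM,Ha}, the mapping cone gives an exact sequence of $\Lambda$-modules
\[
(A')^\vee\to\Lambda\to A\to(A')^\vee\to\Lambda,
\]
up to shifts, in which the outer maps are dual to $\Lambda\to A'$. This has two consequences.
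\begin{enumerate}
\item One has $e_S=0$ in $A$ if and only if $e_{[c]\setminus S}\neq0$ in $A'$.
\item The cokernels of $\Lambda\to A$ and $\Lambda\to A'$ are dual $\Lambda$-modules. The class $D$ is paired with $D^*=E_{[c]}+\Gamma-D$.
\end{enumerate}
Note that $w(D^*)-\kappa'=\kappa-w(D)$ and $h(D^*)=c+1-h(D)$.
\end{chunk}

\begin{chunk}\label{pfbasis}\textbf{Proof of Theorem \ref{basis}.}
We begin with the statements about $\Omega$, working in all of $L$. One has $q(D-\Gamma)=q(D)+\kappa-w(D)$, so
\[
q(D)-\eps(D)=\min\{q(D),q(D-\Gamma)\}.
\]
Thus $D\in\Omega$ means that $q(D)\geq0$, $q(D-\Gamma)\geq0$, and $a(D)\geq0>a(D-\Gamma)$.

Let $X$ be a class with $q(X)\geq0$. By \eqref{q}, if $a(X)<0$, then $b(X)\leq0$. If $a(X)\geq0$, then $b(X)\geq0$, with equality only when $X$ is Koszul. Direct computation gives
\[
q'(D^*)=q(D-\Gamma),\qquad q'(D^*-\Gamma)=q(D).
\]
It follows that $D\mapsto D^*$ is a bijection between the non-Koszul classes of $\Omega$ and those of $\Omega'$, and that it preserves the minimum above. A Koszul class $E_S$ has $q=0$, and it lies in $\Omega$ if and only if $\delta_S\leq\kappa$.

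If $\Gamma=G_r$, then $\Omega'$ is empty and $\Omega$ consists of the Koszul classes. An $F$-swap carries $\Omega(\Gamma)$ onto $\Omega(s\Gamma)$, and a $G$-swap does the same for $\Omega'$. By Lemma \ref{descent} and induction on $k+k'$, both sets are finite and the minimum is zero on them. This proves (ii) for $a\leq\kappa$, and with it Lemma \ref{bounds}(i),(ii). If $a(D)=k$, then $q(D-\Gamma)\leq0$ by \eqref{q}, which gives (ii) in this case too.

The finite set $\Omega$ is stable under permutations of the infinitely many $G_r$ with $\mu_r=0$. So $a_r=0$ on $\Omega$ for these $r$, and likewise $b_j=0$ when $\lambda_j=0$. Suppose $D\in\Omega$ has $a_r<0$, and choose $r'$ with $\mu_{r'}=0$. By \eqref{q}, adding $G_r-G_{r'}$ decreases neither $q(D)$ nor $q(D-\Gamma)$. The result is a class in $\Omega$ with $a_{r'}=-1$, a contradiction. The same argument gives $b_j\geq0$. For non-Koszul $D\in\Omega$ we have $D^*\cdot G_r=\gamma_r-(b-a_r)$, so Lemma \ref{bounds} for $\Omega'$ gives
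\begin{equation}\label{ar}
b-a_r\geq\min\{\gamma_r,\eps(D)\}\geq0.
\end{equation}

Next we prove (i) for both $A$ and $A'$, together with the statement
\begin{equation}\label{kos}
e_S\neq0\text{ in }A\iff\delta_S\leq\kappa\qquad(S\subseteq[c])
\end{equation}
and its mirror. We induct on $k+k'$, the cases $k=0$ and $k'=0$ being clear.

Exactly one of $\delta_S\geq k$ and $\delta_{[c]\setminus S}\geq k'$ holds. By \ref{cone}(i) and symmetry, it suffices to show that $\delta_S\geq k$ implies $e_S=0$ in $A$. Apply Lemma \ref{descent}. If there is a descending $F$-swap, then (i) holds for $A$ by induction, so $A_{E_S}=0$. Otherwise there is a descending $G$-swap at an index in $S$. It leaves $[c]\setminus S$ in the linking sequence, so $e_{[c]\setminus S}\neq0$ in $A'$ by induction, and hence $e_S=0$ in $A$. This proves \eqref{kos}.

A descending swap gives (i) for one of $A$ and $A'$. It follows for the other from \eqref{kos}, \ref{cone}(ii), and the bijection $D\mapsto D^*$.

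Statement (v), the bound $h\leq c$, and the description of the classes with $h=c$ follow from (i) and \ref{cone}(ii). A non-Koszul class $D$ occurs in $\Tor_{h(D)-1}^U(I_\Gamma/(\mathbf{x}),\Bbbk)$. This module is generated in degrees $\delta_{c+j}+1$, and the least degree in a minimal resolution rises at each step. Hence $w(D)\geq\min\delta_{c+j}$. In the same way $w(D^*)\geq\min\gamma_r\geq k'-k$, which gives $w(D)\leq2\kappa$. \qed
\end{chunk}

\begin{chunk}\textbf{Proof of Theorem \ref{model}.}
Choose a chain of links from a complete intersection to $I$. Take $d$ and $t$ larger than the number of generators of each ideal in the chain.

The elements $\exp(rX)$, where $r\in R$ and $X$ is a Chevalley generator, act on $\C\otimes R$ by algebra automorphisms. The group they generate contains $\SL_{c+d}(R)$ and $\SL_{c+t}(R)$. A \emph{point} is a homomorphism $\psi=\psi_0\circ g\colon\C\to R$, where $g$ is in this group and $\psi_0$ takes the coefficient of the highest weight vector in each $V(nE_1)$. Let $I(\psi)$ be generated by all $\psi(p_{E_l})$. Let $J(\psi)$ be generated by the sequence $\mathbf{x}(\psi)=\psi(p_{E_1}),\dots,\psi(p_{E_c})$ and the $\psi(p_{G_r})$.

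Suppose that $\mathbf{x}(\psi)$ is a regular sequence in $\m$. Apply the Birkhoff decomposition over $\Bbbk$ \cite{PK} to $g$ modulo $\m$. After composing $\psi$ with an element of the Borel subgroup over $\Bbbk$, there is a $\Gamma$ such that $\psi(p_\Gamma)$ is a unit and all other weight spaces of $V$ map into $\m$. The Borel subgroup preserves the three subspaces of $V$ that define $(\mathbf{x}(\psi))$, $I(\psi)$, and $J(\psi)$, so these ideals are unchanged.

We obtain a map $U_\Gamma\to R$ that sends $\mathfrak{n}$ into $\m$ and extends $(\mathbf{x})$, $I_\Gamma$, and $J_\Gamma$ to these three ideals. Each extension has grade $c$ or is the unit ideal. By Lemma \ref{link} and perfection, the free resolutions over $U_\Gamma$ and their duals stay acyclic over $R$. Consequently $J(\psi)=(\mathbf{x}(\psi)):I(\psi)$, and symmetrically.

Using $\SL_{c+t}(R)$, we find a point for which $\mathbf{x}(\psi)$ generates the initial complete intersection, $\psi(p_{G_1})=1$, and all $\psi(p_{F_j})=0$. Now suppose $I(\psi)$ is an ideal of the chain. Over a local ring, two generating tuples of an ideal that have the same nonminimal length differ by an element of the special linear group. So we can change $\psi$ by an element of $\SL_{c+d}(R)$ to make $\mathbf{x}(\psi)$ the next linking sequence. Then $J(\psi)$ is the next ideal. Continuing, with the roles of $F$ and $G$ exchanged at each link, we reach $I$. By symmetry we may assume that $I=I(\psi)=I_\Gamma R$.

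Let $Y$ be a multigraded semifree DG algebra resolution of $U/I_\Gamma$ over $U$. Then $Y\otimes_UR$ resolves $R/I$, so $K\simeq Y\otimes_U\Bbbk$. The differential of the latter lowers the coordinate $a$ of a class by $k$, and its homology lies in $0\leq a<k$.

Build a quasi-isomorphism $C\to Y\otimes_U\Bbbk$ from a semifree DG algebra by adjoining homogeneous variables, first to represent homology classes and then to kill cycles. Every variable has $a\geq0$, so all elements of $C$ with $a<k$ are cycles. The elements with $a\geq k$ and their boundaries span a DG ideal. The quotient by this ideal is $A$, and the projection is a quasi-isomorphism. \qed
\end{chunk}

\begin{chunk}\label{moves}
Fix $l\leq c$. Call a pair $D,D+E_l$ in $\Omega$ \emph{good} if $e_lv_D\neq0$. The two classes of a pair are either both Koszul or both non-Koszul. A Koszul pair is good by \eqref{kos}. By \ref{cone}(ii), a non-Koszul pair is good if and only if the pair $(D+E_l)^*,D^*$ in $\Omega'$ is good.

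We use two \emph{moves} at an index $i\leq c$ with $i\neq l$. The first is an $F$-swap $s$, which replaces $(\Gamma,D)$ by $(s\Gamma,sD)$. The second passes to the link, applies the $G$-swap $s$ in $E_i-G_r$, and links back. It replaces $(\Gamma,D)$ by $(s\Gamma,\,sD+E_i-G_r)$. The effect on the coordinates of $D$ is
\[
(m_i,b_j)\mapsto(a-b_j,\ a-m_i)\qquad\text{or}\qquad(m_i,a_r)\mapsto(b-a_r-1,\ b-m_i-1).
\]
Moves preserve $w(D)-\kappa$ and goodness. If a Koszul pair is met on either side of a link, we stop, since the pair is then good.

Otherwise, descending moves lead to a position in which no descending swap at an index $i\neq l$ remains. In that position Lemma \ref{descent} gives
\begin{equation}\label{stuck}
\delta_i\leq\min_{j,r}\{\delta_{c+j},\gamma_r\}<\delta_l\qquad\text{for all }i\in[c]\setminus\{l\}.
\end{equation}
\end{chunk}

\begin{chunk}\textbf{Proof of Theorem \ref{products}(i) and (ii).}
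After an $F$-swap we may assume $l\leq c$. Passing to the link turns (ii) into (i). In (i) we may assume \eqref{stuck}. Since $\kappa-w(D)\geq\delta_l$, Lemma \ref{bounds}(i) gives $m_l=0$ and $m_i\in\{0,-1\}$ for all $i\leq c$.

If $D$ is not Koszul, then $b\geq1$, and $h(D)\leq c-1$ shows that $m_i=0$ for some $i\in[c]\setminus\{l\}$. As $q(D)=0$, Lemma \ref{small} gives $a_r=b$ or $b_j=a+1$ for some $r$ or $j$. The corresponding move at $i$ makes $m_i=-1$ and lowers $a+b$ by one. Repeating this, we reach a Koszul pair. \qed
\end{chunk}

Part (iii) will be reduced to the following case of Gorenstein ideals with $c+2$ generators.

\begin{lemma}\label{gor}
Suppose $\mu_1=k\geq2$ and $\lambda_1+\lambda_2=k'$, and put $H=G_1+F_1+F_2$. Then $e_lv_{H-E_l}\neq0$ for every $l\leq c+2$ with $\delta_l\geq1$.
\end{lemma}

\begin{proof}
In this proof the indices run up to $c+2$. We have $H^2=1$, $H\cdot E_i=0$, and $\Gamma=kH-\sum\delta_iE_i$, so that
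\[
\sum\delta_i=3k-1,\qquad\sum\delta_i^2=k^2+1.
\]
Since $k\geq2$, these equations force all $\delta_i\leq\kappa$ and at least five $\delta_i\neq0$. After sorting, $\delta_{c-2}\geq1$.

The elements $f_1,\dots,f_{c+2}$ minimally generate $I_\Gamma$. Their Koszul homology vanishes above degree $2$, and $\mathrm{H}_2\cong J_\Gamma/(\mathbf{x})\cong U/I_\Gamma$. Let $\Xi=\sum_{i<j}X_{ij}e_ie_j$ be a homogeneous cycle generating $\mathrm{H}_2$, with $(X_{ij})$ skew-symmetric. It has multidegree $H-3\Gamma$, and all $X_{ij}\in\mathfrak{n}$. Its contractions $\zeta_i=\sum_jX_{ij}e_j$ are cycles.

Extend the Koszul complex to a multigraded semifree resolution $Y$ of $U/I_\Gamma$. Choose homogeneous $z_i\in Y_2$ and $\omega\in Y_3$ with $\partial z_i=\zeta_i$ and $\partial\omega=\Xi$. They define elements $[z_i]\in A_{H-E_i}$ and $[\omega]\in A_H$.

\emph{Step 1: one has $k\,e_i[z_i]=-\delta_i[\omega]$ for all $i$.} Let $\nabla$ be a derivation of $U$. Differentiating $\sum_if_iX_{ij}=0$ shows that
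\[
C(\nabla)=\sum_i\nabla(f_i)z_i+\sum_{i<j}\nabla(X_{ij})e_ie_j
\]
is a cycle, and hence a boundary. It is $U$-linear in $\nabla$. So if $\nabla$ is the Euler derivation of a linear functional $\tau$ on multidegrees, then $C(\nabla)\in\partial(\mathfrak{n}Y_3)$.

Put $\tau_i=\tau(E_i-\Gamma)$ and $\sigma=\tau(H-3\Gamma)$. Then $\nabla f_i=\tau_if_i$ and $\nabla X_{ij}=(\sigma-\tau_i-\tau_j)X_{ij}$, which gives
\[
C(\nabla)=\partial\Bigl(\sum\tau_ie_iz_i+\sigma\omega\Bigr).
\]
Therefore $\sum\tau_ie_i[z_i]+\sigma[\omega]=0$ in $A$. The classes $E_i-\Gamma$ are independent, and $k(H-3\Gamma)=\sum\delta_i(E_i-\Gamma)$. So the $\tau_i$ are arbitrary and $k\sigma=\sum\delta_i\tau_i$. The claim follows.

\emph{Step 2: a class $D\in\Omega$ with $h=2$ and $w<\kappa$ is $E_i+E_j$ or $H-E_i$.} Apply descending moves at arbitrary indices. Each acts on $H-D$ by the reflection $s$. Since $w(D^*)>\kappa'$, the class $D^*$ is never Koszul, so $D$ eventually becomes a Koszul class $E_i+E_j$. As $H-E_i-E_j\in WG_1$, the original class satisfies $H-D\in WG_1$, and hence $a(D)\leq1$. Now $q(D)=0$ and $m_i\geq-1$ leave only the two listed forms.

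\emph{Step 3: one has $[z_l]\neq0$ for $l\geq c-1$.} Let $l\geq c-1$ be the largest index for which this fails. Then $\zeta_l$ is an $\mathfrak{n}$-combination of minimal syzygies of smaller weight. By Step 2 and Theorem \ref{products}(i), there are homogeneous $r_i\in\mathfrak{n}$ such that $\zeta_l-\sum_{i>l}r_i\zeta_i$ is a Koszul boundary.

Let $\zeta=\sum s_ie_i$ be any Koszul cycle. The $3$-cycle $\zeta\,\Xi$ is a boundary, and so are its contractions $s_i\Xi-\zeta\zeta_i$. Hence $(s_l-\sum r_is_i)\Xi$ is a boundary, that is, $s_l-\sum r_is_i\in I_\Gamma$.

This is the condition needed to extend the assignment $e_l\mapsto1$, $e_i\mapsto-r_i$ for $i>l$, and $e_i\mapsto0$ for $i<l$ over the variables of degree $2$ to a $U$-linear chain derivation of $Y$. It extends over the remaining variables by acyclicity. We obtain a derivation $\iota$ of $A$, of class $-E_l$, with $\iota(e_l)=1$.

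Put $v=v_{H-E_{c-2}}$. Since $1\leq\delta_{c-2}\leq\delta_l$, Lemma \ref{bounds}(i) shows that neither of the classes $H-E_{c-2}\pm E_l$ lies in $\Omega$. So $v=\iota(e_lv)+e_l\iota(v)=0$, a contradiction.

\emph{Step 4: induction on $k$.} By Steps 1 and 3, it suffices to show that the pair $H-E_{c-1},H$ is good. If $\delta_{c-1}=1$, this is Theorem \ref{products}(ii). Otherwise apply the descending move for $E_c-G_1$. It fixes the pair and preserves the hypotheses on $\lambda$ and $\mu$. The new value of $k$ is smaller, and it is at least $\delta_{c-1}\geq2$. So the pair is good by induction.
\end{proof}

\begin{chunk}\textbf{Proof of Theorem \ref{products}(iii).}
By (ii) we may assume $\delta_l\geq2$. We may also assume $l\leq c$ and \eqref{stuck}. The minimum in \eqref{stuck} is positive: otherwise $k+k'-1=\delta_l\leq\min\{k,k'\}$, which forces $\delta_l\leq1$.

Put $X=D+E_l$, so that $q(X)=1$ and $m_l(X)=0$. Since $\kappa-w(D)=\delta_l-1$, Lemma \ref{bounds} gives $m_i(X)\in\{0,-1\}$ for $i\leq c$, with $m_i(X)=-1$ only if $\delta_i=0$. For such $i$, parts (i) and (ii) show that multiplication by $e_i$ is nonzero on $v_{D-E_i}$ and on $v_{X-E_i}$. So we may assume $m_i(X)=0$ for all $i\leq c$.

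Lemma \ref{bounds}(ii) gives $b_j\leq a$ for $X$, and \eqref{ar} gives $a_r<b$. In particular $b\geq2$, so equality holds in Lemma \ref{small}. After renumbering,
\[
X=G_1+F_1+F_2\qquad\text{or}\qquad X=G_1+G_2+2F_1.
\]
In the first case, $w(X)=k$ means $\mu_1=k$ and $\lambda_1+\lambda_2=k'$, and Lemma \ref{gor} applies.

In the second case, $w(X)=k$ means $\lambda_1=k'$ and $\mu_1+\mu_2=k$. Then $J_\Gamma$ is Gorenstein, so $A'$ has Poincar\'e duality \cite{AG}, with top class $E_{[c]}+\Gamma-F_1$. The class dual to $X^*$ is $H'=F_1+G_1+G_2$, so $v_{X^*}v_{H'}\neq0$. The mirror of Lemma \ref{gor} gives $v_{H'}\in e_lA'$. Hence $e_lv_{X^*}\neq0$, and the pair is good by \ref{moves}. \qed
\end{chunk}

\begin{chunk}\textbf{Proof of Theorem \ref{products}(iv).}
The simple root $\alpha=E_c-G_1$ has $w(\alpha)>0$ by \eqref{HU}. Let $\varphi$ be the exponential of a root vector for $\alpha$. We may normalize so that $\varphi$ fixes every $p_{E_l}$ and sends $p_{G_1}$ to $p_{G_1}+p_{E_c}$. No class $\Gamma-n\alpha$ with $n\geq1$ is a $\mathfrak{g}$-weight of $V$, since its product with $\Gamma$ is less than $-1$. So $\varphi$ induces an automorphism of $U_\mathfrak{n}$. There is a unit $\upsilon\equiv1$ modulo $\mathfrak{n}$ such that
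\[
\varphi(f_l)=\upsilon f_l,\qquad\varphi(g_1)=\upsilon(g_1+f_c).
\]
Hence $\varphi$ acts on $A$ as an algebra automorphism.

A homogeneous relation $g_1f_{c+1}=\sum_{i\leq c}s_if_i$ defines an element $v\in A_z$. Apply $\varphi$ to this relation. Since all syzygies of $\mathbf{x}$ are Koszul, we find
\[
\varphi(v)=v\pm e_ce_{c+1}+v',
\]
where $v'$ is a combination of products $e_ie_{i'}$ with $i,i'\leq c$.

Let $j\geq1$ satisfy $jw(z)\leq\kappa/2$, and assume inductively that $v^{j-1}\neq0$. The component of $\varphi(v^j)$ of class $(j-1)z+E_c+E_{c+1}$ is $\pm jv^{j-1}e_ce_{c+1}$. This class has weight at most $(j+1)w(z)\leq\kappa$, and $z\cdot E_c=z\cdot E_{c+1}=0$. So the component is nonzero by part (i), and $v^j\neq0$. \qed
\end{chunk}

\end{document}
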